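# The Number of Finite Groups and the Dimension of the Variety of Lie Algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an asymptotic formula for the number of groups of order $p^n$, uniform in $p$. Its logarithm to the base $p$ is $\frac2{27}n^3-\frac49n^2+O(n)$, and almost all of these groups have a central elementary abelian Frattini subgroup. We deduce that almost all finite groups are $2$-groups. By joining an arbitrary Lie algebra to a nilpotent boundary point, we also find, for all large $n$, the exact dimension and the unique largest component of the variety of $n$-dimensional complex Lie algebras.

## 0. Introduction

Let $f(N)$ be the number of isomorphism classes of groups of order $N$. Say that a finite $p$-group has *Frattini class two* if its Frattini subgroup is central and of exponent dividing $p$. Higman [H] used these groups to show that $\log_pf(p^n)\ge\frac2{27}n^2(n-6)$. Sims [S] obtained the upper bound $\frac2{27}n^3+O(n^{8/3})$. Newman and Seeley lowered the error to $O(n^{5/2})$, see [BNV], and this is the best earlier bound known to us. Pyber [Py] extended the leading term to groups of arbitrary order.

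Raising $n$ by one changes the leading term by only about $\frac29n^2$. These bounds therefore leave open three old questions, for which see [BNV, Ch. 22] and [M].

1. Is the error in Sims' theorem $O(n^2)$?
2. Do almost all groups of order $p^n$ have Frattini class two?
3. Are almost all groups of order at most $N$ $2$-groups?

We answer all three affirmatively. Theorem 4.3 states that, for an absolute constant $c>0$,
$$f(p^n)=\bigl(1+O(p^{-cn^2})\bigr)\sum_{r}\frac1{|GL_r(\mathbb F_p)|}\begin{bmatrix}r(r+1)/2\\ n-r\end{bmatrix}_p .\tag{0.1}$$
The bracket is the Gaussian binomial coefficient, and the sum comes from the groups of Frattini class two. In particular Higman's exponent is correct to within $O(n)$. The third question is settled in Theorem 5.1. We also find that almost every group of order $p^n$ has a $p$-group of automorphisms. Helleloid and Martin [HM] proved this for groups counted by rank and class instead of by order.

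There is a parallel problem for the variety $\mathcal L_n$ of Lie brackets on $\mathbb C^n$. Neretin [N] showed that its dimension is $\frac2{27}n^3+O(n^{8/3})$. We prove in Theorem 6.4 that for all large $n$
$$\dim\mathcal L_n=r+(n-r)\binom{r+1}2,\qquad r=\Bigl\lfloor\frac{2n+1}3\Bigr\rfloor .\tag{0.2}$$
Exactly one component has this dimension. Its general member is solvable but not nilpotent, and two-step nilpotent algebras lie on its boundary.

Our argument has a parallel in work on a different quadratic system. Gerstenhaber and Giaquinto [GG] study the modified classical Yang–Baxter equation through limits of its solutions, at which the equation becomes simpler. They obtain the limits as extreme coefficients of one-parameter families [GG, 5.1]. They then compare parameter counts with a large linear space on which the limiting equation holds identically [GG, 4.3]. Here a pencil joins each solvable Lie algebra to a nilpotent one (Proposition 6.2), and the relations of a $p$-group are controlled by their leading terms (Lemma 1.4). The linear space consists of the structures of class two.

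There is a price for leaving that space. Proposition 3.1 shows that each factor $p$ by which the Frattini subgroup fails to be central and elementary costs a factor $p^{cn^2}$ in the count. Sections 1 and 2 rework Sims' method for the lower $p$-central series, and the ideas there are his.

Throughout, $n$ is large. Implied constants are absolute, and so independent of $p$. "Bounded" means bounded by an absolute constant, and $c$ is a positive absolute constant which may change from line to line.

## 1. The lower $p$-central series

For a finite $p$-group $G$ put $P_1=G$ and $P_{i+1}=[P_i,G]P_i^p$. Then $\Phi=P_2$ is the Frattini subgroup and $[P_i,P_j]\le P_{i+j}$. Write $V=G/\Phi$ and $W=P_2/P_3$.

**Definitions 1.1.** Let $|G|=p^n$.

1. Put $r=\dim V$, $w=\dim W$ and $m=n-r$.
2. For a subspace $U\subset V$, let $U^{(2)}\subset W$ be spanned by the $p$th powers and commutators of lifts of elements of $U$. The *Sims rank* $s$ is the least dimension of a $U$ with $U^{(2)}=W$.
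3. Let $Z$ be the group of elements of $\Phi$ which are central in $G$ and have order dividing $p$. The *defect* $u$ is defined by $|\Phi:Z|=p^u$.

Thus defect zero means Frattini class two. For $i\ge2$, $a\in P_{i-1}$ and $g,h\in G$, the standard commutator identities give, modulo $P_{i+2}$,
$$[[a,h],g]\equiv[[a,g],h]\,[a,[h,g]],\qquad [a^p,g]\equiv[a,g]^p\,[[a,g],a]^{\binom p2}.\tag{1.2}$$

**Lemma 1.3.** *Let $H\le G$, let $C$ be a central subgroup with $C^p=1$, and suppose that $P_2\le P_2(H)P_3C$. Then $P_i=P_i(H)$ for $i\ge3$. If $C=1$, this also holds for $i=2$.*

*Proof.* It suffices to show, for $i\ge2$, that $P_i\le P_i(H)P_{i+1}C$ implies $P_{i+1}\le P_{i+1}(H)P_{i+2}$. Modulo $P_{i+2}$, the elements $b^p$ and $[b,g]$ depend multiplicatively on $b\in P_iC$ and are trivial for $b\in P_{i+1}C$. So we may take $b=[a,h]$ or $b=a^p$, with $a\in P_{i-1}(H)$ and $h\in H$. Then $b^p\in P_{i+1}(H)$. For $[b,g]$ apply (1.2), using $[a,g]\in P_i(H)P_{i+1}C$ and $[h,g]\in P_2(H)P_3C$. ∎

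Put $d_2(Q)=\dim H^2(Q,\mathbb F_p)$. A $p$-group $Q$ has at most $p^{jd_2(Q)}$ central extensions by $(\mathbb Z/p)^j$.

**Lemma 1.4.** *Let $x_1,\dots,x_r$ be a minimal generating set of a $p$-group $Q$ with $|\Phi(Q)|=p^m$. Let $U_i\subset V$ be spanned by $x_1,\dots,x_i$, and let $s$ be any integer with $U_s^{(2)}=W$. Then*
$$d_2(Q)\le\binom{r+1}2+(s+1)m-\sum_{i<s}\dim U_i^{(2)}.$$

*Proof.* Write $Q=F/R$ with $F$ free on the $x_i$. Then $d_2(Q)=\dim R/[R,F]R^p$. For each $k\ge2$ choose words $y\in P_k(F)$, said to have weight $k$, which give a basis of $P_k(Q)/P_{k+1}(Q)$. Take those of weight two among the $x_j^p$ and $[x_j,x_{j'}]$, so that for every $i$ the ones involving only $x_1,\dots,x_i$ give a basis of $U_i^{(2)}$.

Choose relators expressing each of the following elements as a word in $y$'s of higher weight, the $x_i$ having weight one:

- all $x_i^p$ and all $[x_i,x_j]$ with $i<j$;
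- all $y^p$;
- all $[y,x_l]$ with $l\le s$, except when $y$ has weight two and involves only $x_1,\dots,x_{l-1}$.

Their number is the asserted bound. Let $\tilde Q$ be the quotient of $F$ by these relators and $[R,F]R^p$. It is a central extension of $Q$ by an elementary abelian group $C$, and we must show that $C=1$.

Let $N_k\le\tilde Q$ be generated by the $y$ of weight at least $k$. We show by descending induction on $k\ge2$ that $N_k$ is normal, of order at most $|P_k(Q)|$. Assume this for $k+1$ and work in $Q^*=\tilde Q/N_{k+1}$, where $P_{k+2}(Q^*)=1$. The group $Y$ generated by the $y$ of weight $k$ and the image of $C$ is elementary abelian and contains $P_k(Q^*)$.

We claim that $x_1,\dots,x_s$ centralize $Y$. For $k\ge3$ this is among the relations. For $k=2$ use induction on $l$. An omitted $y$ is a power or commutator of generators preceding $x_l$, and these centralize $Y$. Hence $[y,x_l]=1$ by (1.2).

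Now Lemma 1.3, with $H=\langle x_1,\dots,x_s\rangle$, gives $P_{k+1}(Q^*)=P_{k+1}(H)=1$. So the $y$ of weight $k$ are central of order dividing $p$ in $Q^*$, which completes the induction. Finally $\tilde Q/N_2$ is elementary abelian on $r$ generators, so $|\tilde Q|\le|Q|$. ∎

## 2. Groups of large Sims rank

**Lemma 2.1.** *Every nonzero $U\subset V$ has a hyperplane $U'$ with $\dim U'^{(2)}\ge\min(\dim U^{(2)},\ \dim U-2)$.*

*Proof.* Put $i=\dim U$ and $w'=\dim U^{(2)}$. A nonzero linear form $\lambda$ on $U^{(2)}$ kills $U'^{(2)}$ for at most $p+1$ hyperplanes $U'$. Indeed, a nonzero alternating form $\lambda([x,y])$ has at most $p+1$ isotropic hyperplanes. If that form is zero, then $\lambda(x^p)$ is a nonzero linear form on $U$, and $U'$ must be its kernel.

If the lemma fails, every $U'^{(2)}$ has codimension at least $\ell=\max(1,w'-i+3)$, and $\ell\le w'$. Counting pairs $(\lambda,U')$ gives
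$$(p+1)(p^{w'}-1)\ \ge\ \frac{p^i-1}{p-1}\,(p^\ell-1)\ \ge\ (p^i-1)p^{\ell-1}\ \ge\ p^{w'+2}-p^{w'},$$
which is false. ∎

**Corollary 2.2.**

1. *Every $U\subset V$ satisfies $\dim U^{(2)}\le w-s+\dim U+1$. In particular $s\le w+1$.*
2. *There is a flag $U_1\subset\dots\subset U_s$ with $\dim U_i=i$, $U_s^{(2)}=W$ and $\dim U_i^{(2)}\ge i-1$.*

*Proof.* Apply the lemma repeatedly in the quotient of $G/P_3$ by $U^{(2)}$, starting from $V$. This gives $U''$ of dimension at most $w-\dim U^{(2)}+1$ with $(U+U'')^{(2)}=W$, which proves (1). For (2), start from $U_s$, for which $w\ge s-1$, and descend by the lemma. ∎

**Proposition 2.3.** *The number of groups of order $p^n$ and Sims rank $s$ is at most $p^A$, where*
$$A=\max\bigl(\tfrac1{16}n^3,\ \tfrac2{27}n^3-\tfrac12s^3\bigr)+O(n^{8/3}).$$

*Proof.* Fix $r$ and $w$. The group $G/P_3$ is determined by the $\binom{r+1}2$ elements $x_i^p,[x_i,x_j]$ of $W$. Divide the generators into $\lceil n^{1/3}\rceil$ blocks of size at most $n^{2/3}+1$. By Corollary 2.2(1), the elements belonging to any two blocks lie in a subspace of dimension at most $w-s+O(n^{2/3})$. There are $p^{O(n^{8/3})}$ choices for all these subspaces. So $G/P_3$ contributes $\frac12r^2(w-s)+O(n^{8/3})$ to the exponent.

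We reach $G$ from $G/P_3$ by $m-w$ central extensions by $\mathbb Z/p$. By Lemma 1.4 and Corollary 2.2(2), an intermediate group of order $p^{r+j}$ has $d_2\le\binom{r+1}2+(s+1)j-\binom{s-1}2$. Sum over $w\le j<m$. Up to $O(n^{8/3})$, the total exponent is at most
$$\tfrac12\bigl(r^2(m-s)+sm^2-ms^2-sw(w-s)\bigr).$$
The last term may be dropped, since $w\ge s-1$. With $x=r/n$ and $y=s/n\le x$, what remains is $\frac12n^3\Psi$, where
$$\Psi=(1-x)(x^2-y^2)+y(1-2x).$$

If $x\ge\frac12$, then $\Psi\le\frac4{27}-(1-x)y^2$, and $1-x\ge y-1/n$.

If $x\le\frac27$, then $\Psi$ increases with $y$ on $[0,x]$, so $\Psi\le x(1-2x)\le\frac18$.

If $\frac27\le x\le\frac12$, maximizing over $y$ gives $\Psi\le x^2(1-x)+(1-2x)^2/(4(1-x))$. This function is convex on the interval and is at most $\frac18$ at both ends. ∎

## 3. The cost of a positive defect

**Proposition 3.1.** *Let $0\le v\le u$ and $s+v\le r$. The number of groups of order $p^n$ with invariants $r,s,u$ is at most $p^B$, where*
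$$B=m\binom{r+1}2+(s+1)um-v\binom{r-s-v}2 .$$

*Proof.* We choose minimal generators $x_1,\dots,x_r$ in a suitable order and put $G_k=\langle x_1,\dots,x_k\rangle$. By Lemma 1.3 the first $s$ can be chosen with $\Phi(G_s)=\Phi$. Then $\Phi(G_k)=\Phi$ and $G_k$ is normal for all $k\ge s$. Choose each of the next $v$ generators so that it makes the centralizer $C_\Phi(G_k)$ strictly smaller, unless that centralizer is already central in $G$. Hence

$(*)$ either $|C_\Phi(G_{s+v})|\le p^{m-v}$, or $C_\Phi(G_{s+v})$ is central in $G$.

We first count the groups $G_s$. Starting from $(\mathbb Z/p)^s$, we reach $G_s/Z$ by $u$ central extensions by $\mathbb Z/p$, and then $G_s$ by one central extension by $(\mathbb Z/p)^{m-u}$. Each group being extended has $s$ generators and a Frattini subgroup of order at most $p^u$. By Lemma 1.4, the groups $G_s$ contribute at most
$$m\Bigl(\binom{s+1}2+(s+1)u\Bigr)$$
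to the exponent.

For $k\ge s$, the group $G_{k+1}$ is determined by $G_k$, the element $x_{k+1}^p\in\Phi(G_k)$, and the automorphism of $G_k$ induced by $x_{k+1}$. This automorphism lies in the group $\Gamma_k$ of automorphisms acting trivially on $G_k/\Phi(G_k)$.

An element of $\Gamma_k$ fixing $x_1,\dots,x_{i-1}$ sends $x_i$ to $x_iz$ with $z\in\Phi$. Suppose that $i>s+v$. The automorphism then fixes the normal subgroup $G_{i-1}\ge\Phi$ pointwise. So $z$ centralizes $G_{i-1}$, and $(x_iz)^p=x_i^p$. In the first case of $(*)$ there are at most $p^{m-v}$ such $z$. In the second, $z$ is central and $z^p=1$, so $z\in Z$ and the same bound holds. Therefore
$$\log_p|\Gamma_k|\le mk-v\max(0,\,k-s-v).$$
The step from $G_k$ to $G_{k+1}$ contributes at most $m+\log_p|\Gamma_k|$. Summing over $s\le k<r$ gives $B$. ∎

**Theorem 3.2.** *For all large $n$, all $p$ and all $u$, the number of groups of order $p^n$ and defect $u$ is at most*
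$$p^{\frac2{27}n^3+2n^2-cun^2}.$$

*Proof.* There are at most $(n+1)^2$ pairs $(r,s)$, and we treat each separately. Since $u\le n$, any exponent of the form $(\frac2{27}-c)n^3$ is acceptable.

If $s>n/1000$, Proposition 2.3 gives such an exponent. If $s\le n/1000$ and $r<0.6n$, Proposition 3.1 with $v=0$ gives $0.073n^3+O(n^2)$, which is also of this form.

Otherwise $s\le n/1000$ and $u\le m\le0.4n$. Take $v=\min(u,\lfloor n/5\rfloor)\ge u/3$. Then $r-s-v\ge0.399n$, and
$$(s+1)um-v\binom{r-s-v}2\le-\frac{un^2}{40}.$$
Finally $m\binom{r+1}2\le\frac2{27}n^3+n^2$. ∎

The theorem disposes of large defects. Small ones are handled by a structural statement.

**Proposition 3.3.** *If $G$ has defect $u$, the centre of $\bar G=G/Z$ has index at most $p^{u(2u+1)}$. Moreover $\bar G=K\times E$, with $E$ elementary abelian and $|K|\le p^{u(2u+3)}$.*

*Proof.* The Frattini subgroup $\bar\Phi$ of $\bar G$ has order $p^u$. By Corollary 2.2(1) and Lemma 1.3 there is a subgroup $H\le G$, with at most $u+1$ generators, such that $\Phi=\Phi(H)Z$. After adding at most $u$ generators we may assume that $C_\Phi(H)$ is central in $G$. Put $L=HZ$, which contains $\Phi$.

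Let $B/Z$ be the centralizer of $L/Z$ in $\bar G$. Conjugacy classes of $\bar G$ have size at most $p^u$, so $B$ has index at most $p^{u(2u+1)}$. An element $g\in B$ acts on $L$ by $h\mapsto h\lambda(h)$, where $\lambda\colon L\to Z$ is a homomorphism killing $\Phi(H)Z=\Phi$. Any $x\in G$ acts trivially on $L/\Phi$ and on $Z$, so the actions of $g$ and $x$ on $L$ commute. Thus $[g,x]\in C_\Phi(H)$ is central, and $[g,x]^p=[g,x^p]=1$. Hence $[g,x]\in Z$, and $B/Z$ is central in $\bar G$.

The elements of order dividing $p$ form a subgroup of index at most $p^u$ in the centre of $\bar G$. In this subgroup choose a complement $E$ to its intersection with $\bar\Phi$. Then $E$ is a direct factor of $\bar G$ of the stated index. ∎

Since $Z\le\Phi$, the dual of $Z$ embeds in $H^2(\bar G,\mathbb F_p)$. Its image $X$ has dimension $z=m-u$. The group $G$ is determined by $\bar G$ and the $\operatorname{Aut}\bar G$-orbit of $X$. For bounded $u$, the Künneth formula gives
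$$\dim H^2(\bar G,\mathbb F_p)=\binom{r+1}2+O(1).\tag{3.4}$$
For $u=0$ we recover Higman's bijection between groups of Frattini class two and orbits of $GL(V)$ on $m$-dimensional subspaces of $H^2(V,\mathbb F_p)$.

## 4. The number of groups of order $p^n$

We count these orbits by the Cauchy–Frobenius lemma, as in [HM]. Eigenspaces are always taken over $\bar{\mathbb F}_p$.

**Lemma 4.1.**

1. *Let $g$ be an invertible operator on an $\mathbb F_p$-space $M$, with all eigenspaces of dimension at most $e$. Then $M$ has at most $p^{ze}$ invariant subspaces of dimension $z$.*
2. *Let $\dim V=r\ge15$, and let the largest eigenspace of $g\in GL(V)$ have codimension $\rho\ge1$. Then every eigenspace of $g$ on $\bigwedge^2V$ has codimension at least $\max(r-2,\ \rho r/10)$.*

*Proof.* (1) Fix $A\in GL_z(\mathbb F_p)$. Triangularizing $A$ shows that the maps $\iota\colon\mathbb F_p^z\to M$ with $g\iota=\iota A$ form a space of dimension at most $ze$. Each invariant subspace arises from $|GL_z(\mathbb F_p)|$ pairs $(A,\iota)$ with $\iota$ injective.

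(2) Extend scalars, and choose $U$ maximal such that $Y=U+gU$ has dimension $2\dim U$. Then $gx\in Y+\langle x\rangle$ for every $x\notin Y$. So either $\dim V/Y\le1$, or $(g-\mu)V\subset Y$ for some scalar $\mu$. In both cases $2\dim U\ge\rho$. Shrink $U$ to dimension $j=\min(\lceil\rho/2\rceil,\lfloor r/4\rfloor)$, and redefine $Y$ accordingly.

Let $a_1,\dots,a_j$ be a basis of $U$, and let $U_1$ be a complement to $g^{-1}Y$. Suppose that $g-\lambda$ kills $\sum a_i\wedge x_i$, with $x_i\in U_1$. Contract with a linear form which kills $U$ and takes the value $\delta_{il}$ on $ga_l$. This gives $gx_i\in Y$, so $x_i=0$. Thus $g-\lambda$ has rank at least $j(r-2j)$, which is at least both $r-2$ and $\rho r/10$. ∎

**Proposition 4.2.** *Let $K$ be a $p$-group and $E$ an elementary abelian group of rank $r'$, with $0.59n\le r'\le n$. Let $0.2n\le z\le0.4n$, and let $\mathcal G$ be the set of $z$-dimensional subspaces of $M=H^2(K\times E,\mathbb F_p)$. Then $GL(E)$ has*
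$$\bigl(1+O(p^{-cn^2})\bigr)\,|\mathcal G|/|GL(E)|$$
*orbits on $\mathcal G$, and all but a proportion $O(p^{-cn^2})$ of them are regular.*

*Proof.* Let $g\ne1$. Let $\rho$ and $\delta$ be the codimensions of its largest eigenspaces on $E$ and on $M$. Since $\bigwedge^2E^*$ is a subquotient of $M$, Lemma 4.1(2) gives $\delta\ge\max(r'-2,\rho r'/10)$ when $\rho\ge1$. If $g$ is scalar, then $p$ is odd and $g$ has different eigenvalues on the summands $E^*$ and $\bigwedge^2E^*$, so $\delta\ge r'$.

In either case $z\le\frac34\delta$. We have $|\mathcal G|\ge p^{z(\dim M-z)}$, so by Lemma 4.1(1) the proportion of $\mathcal G$ fixed by $g$ is at most
$$p^{-z(\delta-z)}\le p^{-c(\rho+1)n^2}.$$

At most $p^{2\rho r'+1}$ elements have a given $\rho$. Indeed, if $\rho<r'/2$ then the relevant eigenvalue lies in $\mathbb F_p$, and otherwise the bound is trivial. So the elements $g\ne1$ have $O(p^{-cn^2})|\mathcal G|$ fixed points in all. This total equals $|GL(E)|\sum(1-1/|\mathrm{Stab}|)$, summed over the orbits, and both assertions follow. ∎

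**Theorem 4.3.** *Formula (0.1) holds, and*
$$\log_pf(p^n)=\tfrac2{27}n^3-\tfrac49n^2+O(n).$$
*All but a proportion $O(p^{-cn^2})$ of the groups of order $p^n$ have Frattini class two and automorphism group $\operatorname{Hom}(V,\Phi)$.*

*Proof.* The $r$th term of (0.1), when nonzero, is $p^{\varepsilon(r)+O(1)}$, where
$$\varepsilon(r)=m\Bigl(\binom{r+1}2-m\Bigr)-r^2.$$
Putting $r=\frac23n+t$ gives $\varepsilon(r)=\frac2{27}n^3-\frac49n^2-\frac12t^2(n+t)+O(n|t|)$. So the maximum is $\frac2{27}n^3-\frac49n^2+O(n)$.

By Theorem 3.2, there is an absolute $u_0$ such that at most $p^{\frac2{27}n^3-n^2}$ groups have defect at least $u_0$. Let $u<u_0$. There are $p^{O(1)}$ choices for $K$ in Proposition 3.3. If $r$ lies outside $[0.6n,0.75n]$, then (3.4) bounds the number of groups by $p^{0.072n^3+O(n^2)}$. The corresponding terms of (0.1) satisfy the same bound.

For $r$ in this interval, Proposition 4.2 applies. For $u=0$ it gives the $r$th term of (0.1), with the stated error. For $1\le u<u_0$ it gives, with (3.4), the exponent
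$$z\Bigl(\binom{r+1}2-z\Bigr)-r^2+O(n)=\varepsilon(r)-u\binom{r+1}2+O(n),$$
which is at most $\varepsilon(r)-cn^2$. This proves (0.1) and the statement on Frattini class.

If the orbit of $X$ is regular, every automorphism of $G$ acts trivially on $V$. For a group of Frattini class two these automorphisms form $\operatorname{Hom}(V,\Phi)$. ∎

## 5. Groups of order at most $N$

We use two published results. Pyber [Py] proved that at most $N^{75\mu+16}$ groups of order $N$ have Sylow subgroups of prescribed isomorphism types, where $\mu$ is the largest exponent in the factorization of $N$. Dietzmann's lemma says that a conjugation-invariant set of $k$ elements, each of order at most $e$, generates a subgroup of order at most $e^k$.

**Theorem 5.1.** *Let $2^n\le N<2^{n+1}$. At most $2^{-cn^2}f(2^n)$ groups have order at most $N$ and different from $2^n$. Hence almost all groups of order at most $N$ are $2$-groups of Frattini class two.*

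*Proof.* By Theorem 4.3 we may discard any family of size at most $2^{\frac2{27}n^3-n^2}$. Let $|G|=2^aq$ with $q$ odd. Since $|G|\ne2^n$, we have $a\le n-1$.

*The odd part is bounded.* Theorem 4.3, Pyber's theorem and the inequality $(\log_23)^2>2$ give
$$\log_2f(2^aq)\le\tfrac2{27}\bigl(a^3+\tfrac12(n+1-a)^3\bigr)+O(n^2).$$
The main term is convex in $a$. So all groups with $n-a$ larger than a suitable constant can be discarded, and we may assume that $q$ is bounded.

The largest normal $2$-subgroup $O$ of $G$ then has index at most $q!$. Given $O$, there are $2^{O(n^2)}$ possibilities for $G$, as one sees by specifying the automorphisms induced by coset representatives and a factor set. We may therefore discard any family of groups $O$ of size at most $2^{\frac2{27}n^3-Cn^2}$, where $C$ is a large constant.

From now on $V,Z,X,r,z,u$ refer to $O$. By Theorem 3.2 we may assume that $u$ is bounded. By (3.4) we may assume that $r,z\ge n/5$.

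*Elements of odd order are almost central.* Let $g$ be an automorphism of $O$ of odd order, and put $\rho=\dim[V,g]$ and $b=\dim[Z,g]$. There are $2^{O(n^2)}$ choices for $O/Z$ together with the action of $g$ on it. The subspace $X$ of $M=H^2(O/Z,\mathbb F_2)$ is invariant under $g$. Inflation $H^2(V,\mathbb F_2)\to M$ has kernel and cokernel of bounded dimension.

Each eigenvalue of $g$ other than $1$ has a distinct Galois conjugate. So the largest eigenspace on $V$ has codimension at least $\rho/2$. By Lemma 4.1, the number of choices for $X$ is at most $2^{z(\dim M-\rho r/20+O(1))}$. The groups $O$ admitting a $g$ with given $\rho$ thus number at most
$$2^{\frac2{27}n^3+O(n^2)-c\rho n^2},$$
and we may assume that $\rho$ is bounded for every $g$.

Then $\dim[M,g]=O(n)$. Since $X=X^g\oplus[X,g]$, there are at most $2^{(z-b)\dim M+O(bn)}$ choices for $X$. So we may assume in the same way that $b$ is bounded. By coprime action, $|O:C_O(g)|\le2^{\rho+u+b}$. Hence every element of odd order in $G$ has a conjugacy class of bounded size.

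*The remaining groups.* The subgroup $T$ generated by the elements of odd order is generated by boundedly many such classes, namely those meeting one fixed Sylow subgroup for each odd prime. By Dietzmann's lemma, $|T|$ is bounded.

We have $G=TP$, with $P$ a Sylow $2$-subgroup. So $G$ is determined by $P$, $T$, a homomorphism $P\to\operatorname{Aut}T$, and an embedding in $P$ of the subgroup $T\cap P$ of $T$. For given $P$ there are $2^{O(n)}$ choices. The groups not yet discarded therefore number at most
$$2^{O(n)}\sum_{a<n}f(2^a)=2^{-\frac29n^2+O(n)}f(2^n).\qquad∎$$

## 6. Boundary points of the variety of Lie algebras

We first describe the components which will turn out to be the largest. Limits of this kind, obtained by scaling a semisimple derivation, also appear in [HT].

**Example 6.1.** Let $m=n-r$ satisfy $1\le m\le\binom{r-1}2$. Choose a hyperplane $\mathfrak h\subset\mathbb C^n$, an $m$-dimensional subspace $Z\subset\mathfrak h$, and a surjection $\bigwedge^2(\mathfrak h/Z)\to Z$. This makes $\mathfrak h$ a two-step nilpotent algebra. Let a fixed $x\notin\mathfrak h$ act by any endomorphism of $\mathfrak h$ which preserves $Z$ and equals $t$ on $\mathfrak h/Z$ and $2t$ on $Z$.

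The closure $\mathcal S_r$ of the resulting set of brackets is irreducible. For $t\ne0$ the spaces $\mathfrak h$ and $Z$ are the first two derived algebras, so the data can be recovered from the bracket. Hence
$$\dim\mathcal S_r=(n-1)+(r-1)m+m\binom{r-1}2+1+(r-1)m=r+m\binom{r+1}2 .$$
The boundary points with $t=0$ are dense among the brackets whose derived algebra is central of dimension $m$. So all such brackets lie in $\mathcal S_r$.

Every solvable algebra lies on a similar pencil. Its boundary point is the nilshadow of [AG], and we include the construction.

**Proposition 6.2.** *Let $\mathfrak s\ltimes\mathfrak r$ be a Levi decomposition. There is a linear map $\sigma\colon\mathfrak r\to\operatorname{Der}\mathfrak r$, with semisimple values commuting with one another and with $\mathfrak s$, such that*
$$[x,y]_t=[x,y]-(1-t)\bigl(\sigma(x)y-\sigma(y)x\bigr)$$
*is a Lie bracket on $\mathfrak r$ for every $t$, and $\mathfrak n=(\mathfrak r,[\ ,\ ]_0)$ is nilpotent. Both $\mathfrak s$ and $\sigma(\mathfrak r)$ act on $\mathfrak n$ by derivations, and $\sigma$ vanishes on $[\mathfrak n,\mathfrak n]+[\mathfrak s,\mathfrak r]+\sigma(\mathfrak r)\mathfrak r$.*

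*Proof.* Let $J$ be the nilradical of $\mathfrak r$, and let $\mathfrak q$ be a Cartan subalgebra of the centralizer of $\mathfrak s$ in $\mathfrak r$. Then $\mathfrak r=\mathfrak q+J$. For $x\in\mathfrak q$, let $\sigma(x)$ act by $\lambda(x)$ on the generalized weight space of $\mathfrak q$ of weight $\lambda$. It is zero for $x\in\mathfrak q\cap J$, so we may extend $\sigma$ by $\sigma(J)=0$.

The spaces $[\mathfrak s+\mathfrak r,\mathfrak r]$ and $\sigma(\mathfrak r)\mathfrak r$ lie in $J$. So the elements $x-(1-t)\sigma(x)$ form a subalgebra of $\sigma(\mathfrak r)\ltimes\mathfrak r$, with the stated bracket. By Lie's theorem $\operatorname{ad}x-\sigma(x)$ is nilpotent. The operator $[x,\ \cdot\ ]_0$ agrees with it on $J$ and maps $\mathfrak r$ into $J$. So $\mathfrak n$ is nilpotent by Engel's theorem. The remaining assertions follow from the definition of $\sigma$. ∎

For a nilpotent Lie algebra $\mathfrak n$, put $V=\mathfrak n/[\mathfrak n,\mathfrak n]$. Let $Z$ be the intersection of $[\mathfrak n,\mathfrak n]$ with the centre, and put $u=\dim[\mathfrak n,\mathfrak n]/Z$.

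**Lemma 6.3.** *The nilpotent brackets on $\mathbb C^n$ with given $u$ form a set of dimension at most $\frac2{27}n^3+3n^2-cun^2$. For each of them the centre of $\mathfrak n/Z$ has codimension at most $u(2u+1)$.*

*Proof.* For $p>n$, the Lazard correspondence [L] identifies nilpotent Lie algebras of dimension $n$ over $\mathbb F_p$ with groups of order $p^n$ and exponent $p$, and it respects $Z$ and $u$. Each algebra accounts for at most $p^{n^2}$ brackets. By the Lang–Weil estimate and Chebotarev's theorem, a nonempty constructible set of dimension $d$ defined over $\mathbb Q$ has at least $\frac12p^d$ points modulo infinitely many primes $p$. Now apply Theorem 3.2 and Proposition 3.3. ∎

Put $D(n)=\max_r(n-r)\binom{r+1}2$. Then $D(n)=\frac2{27}n^3+O(n^2)$ and $D(n)-D(n-1)\ge n^2/5$.

**Theorem 6.4.** *For large $n$, every irreducible component of $\mathcal L_n$ of dimension at least $D(n)-n^2/10$ is one of the $\mathcal S_r$. The unique component of maximal dimension is $\mathcal S_r$ with $r=\lfloor(2n+1)/3\rfloor$, and (0.2) holds.*

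*Proof.* Apply Proposition 6.2, and grade $\mathfrak r$ by the weights of $\sigma(\mathfrak r)$ and of a Cartan subalgebra of $\mathfrak s$. A Lie bracket on $\mathbb C^n$ is then specified by:

- the splitting $\mathfrak s\oplus\mathfrak r$, the bracket of $\mathfrak s$, and its representation on $\mathfrak r$;
- the weight spaces of $\mathfrak r$;
- the map $\sigma$, given by one linear form for each weight;
- the graded nilpotent bracket $\mathfrak n$.

Fixing the discrete invariants, including the additive relations among the weights, divides $\mathcal L_n$ into finitely many constructible families. Take one which is dense in the given component $\mathcal X$.

The first three items involve $O(n^2)$ parameters. By Lemma 6.3, both $k=\dim\mathfrak s$ and $u$ are therefore bounded. The same lemma then gives $\mathfrak n/Z=K\times E$, where $K$ and $E$ are graded, $E$ is abelian, and $\dim K$ is bounded.

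Given the grading and $Z$, the choice of $K$, $E$ and the bracket of $K$ takes $O(n)$ parameters. The bracket of $\mathfrak n$ is then a weight-preserving cocycle with values in $Z$. Such a cocycle vanishes on $[K,K]\wedge E$, so it takes at most
$$\sum_\lambda\dim Z_\lambda\cdot\dim\bigl(\textstyle\bigwedge^2V\bigr)_\lambda+O(n)\tag{6.5}$$
parameters. This quantity must be at least $\frac2{27}n^3-O(n^2)$.

Let $r=\dim V$, let $\lambda_0$ be a weight of $V$ of greatest multiplicity $r_0$, and put $z_0=\dim Z_{2\lambda_0}$. Every weight space of $\bigwedge^2V$ has dimension at most $rr_0/2$. Since $r+\dim Z\le n$, it follows that $r$ and $\dim Z$ both have order $n$ and that $r-r_0$ is bounded. The weights other than $2\lambda_0$ then have multiplicity $O(n)$ in $\bigwedge^2V$. Hence $z_0r^2/2\ge\frac2{27}n^3-O(n^2)$, and $e=n-r_0-z_0$ is bounded.

We now count again, to within $O(n)$. The weight $\lambda_0$ is invariant under the Weyl group of $\mathfrak s$, so it vanishes on the Cartan subalgebra. Thus $\mathfrak s$ acts trivially on a subspace of bounded codimension. There are boundedly many weights, so the first and third items take $O(n)$ parameters. The sum (6.5) is $z_0\binom{r_0}2+O(n)$. The weight spaces and $Z$ take $r_0z_0+O(n)$ parameters if $\lambda_0=0$, and $2r_0z_0+O(n)$ otherwise. Consequently
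$$\dim\mathcal X\le\begin{cases}z_0\binom{r_0+1}2+O(n)\le D(n-e)+O(n),&\lambda_0=0,\\[1mm] z_0\binom{r_0+2}2+O(n)\le D(n-e+1)+O(n),&\lambda_0\ne0.\end{cases}$$
So $e=0$ in the first case and $e\le1$ in the second. As $k\le e$, we have $\mathfrak s=0$.

If $\lambda_0=0$, then $\sigma(\mathfrak r)$ kills $V$, so $\sigma=0$. Also $u=0$. The algebra is two-step nilpotent and lies in $\mathcal S_r$.

If $\lambda_0\ne0$, then $\sigma\ne0$. Since $\sigma$ factors through $V_0$, we get $\dim V_0=1$, $u=0$ and $Z=Z_{2\lambda_0}$. Thus
$$\mathfrak r=\mathbb Cx\oplus\mathfrak r_{\lambda_0}\oplus Z,$$
where $x$ has weight zero and is central in $\mathfrak n$. Then $\operatorname{ad}x=\sigma(x)$, and the algebra is one of those in Example 6.1.

In both cases $\mathcal X=\mathcal S_r$. Finally,
$$\dim\mathcal S_{r+1}-\dim\mathcal S_r=1+\tfrac12(r+1)(2n-3r-2)$$
is positive for $3r\le2n-2$ and negative afterwards. This locates the unique maximum, which exceeds $D(n)$. ∎

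## 7. Closing remarks

Our results are asymptotic, and we have not computed the point beyond which they hold. Some restriction on $n$ is necessary: the Borel subalgebra of $\mathfrak{sl}(3)$ has an orbit of dimension $20$ in $\mathcal L_5$, while the right side of (0.2) is $15$. The classification of finite simple groups enters only in Section 5, through Pyber's theorem.

Neretin [N] and Poonen [Po] found the leading terms of the dimensions of the varieties of associative and of commutative associative algebras. An annihilator can play the part of the centralizer in Proposition 3.1, which suggests the following. We have not proved it.

**Conjecture 7.1.** The varieties of associative and of commutative associative multiplications on $\mathbb C^n$ have dimensions $\frac4{27}n^3+O(n^2)$ and $\frac2{27}n^3+O(n^2)$, respectively.
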